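\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
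\newcommand{\cW}{\mathcal{W}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\KP}{\mathcal{KP}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Lie}{\mathrm{Lie}\,}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Rep}{\mathrm{Rep}\,}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ot}{\otimes}

\begin{document}
\title{S-duality for double affine Hecke categories of simply-laced type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the categories of equivariant coherent sheaves on the affine Grassmannian Steinberg varieties of an adjoint simply-laced group and of its Langlands dual are monoidally equivalent. The equivalence is exact for the Koszul-perverse t-structures and exchanges the electric and magnetic charges of simple objects. For these groups this proves conjectures of Bezrukavnikov--Finkelberg--Mirkovi\'c and of Cautis--Williams. We first show that the Poincar\'e sheaf of the dual Hitchin fibrations is Cohen--Macaulay over a large open subset of the base. We then recover the local categories from Hitchin fibrations on the projective line, by a gluing construction which removes the singularities lying away from the origin.
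\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a complex reductive group. Let $\cR_G$ be the space of triples of \cite{BFN} for its adjoint representation, also called the affine Grassmannian Steinberg variety. The sheaf theory of Cautis and Williams \cite{CWig,CWtm} makes the equivariant coherent sheaves on $\cR_G$ into a rigid monoidal category $\cC_G$, the spherical double affine Hecke category. In \cite{CW2} they equip it with the Koszul-perverse t-structure, whose heart $\KP_G$ models the line defects of 4d $\mathcal N=4$ gauge theory. The simple objects of $\KP_G$ are labeled by a coweight $\lambda$ and a weight $\mu$, their magnetic and electric charges.

The central problem about $\cC_G$ is S-duality. Bezrukavnikov, Finkelberg, and Mirkovi\'c found that its ungraded Grothendieck ring is symmetric in $G$ and $G^\vee$, and conjectured that the symmetry lifts to categories \cite[Sec. 7.9]{BFM}. For the derived space $\cR_G$ their conjecture is stated in \cite[Conj. 1.1.1]{Lia} and \cite[Conj. 1.1]{DFP}. Cautis and Williams conjectured further that the lift matches the hearts and the labels of simple objects \cite[Conj. 1.6]{CW2}. We prove the following, with gradings normalized as in Section \ref{sec:conv}.

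\begin{Theorem}\label{thm:main}
Let $G$ be an adjoint simple group of type $A$, $D$, or $E$. There is a monoidal equivalence
$$S:\cC_G\xrightarrow{\sim}\cC_{G^\vee}$$
which is linear over the grading shifts. It is t-exact for the Koszul-perverse t-structures, and it takes simple objects with label $(\lambda,\mu)$ to simple objects with label $(-\mu,\lambda)$.
\end{Theorem}

Trivializing the grading shifts gives a monoidal equivalence $\Coh^{G_\cO}(\cR_G)\cong\Coh^{G^\vee_\cO}(\cR_{G^\vee})$. Restricting $S^{-1}$ to $\Rep G^\vee$ gives the coherent Satake functor predicted by \cite[Conj. 1.7]{CW2}. We do not treat groups which are not simply laced, or isogeny forms strictly between $G$ and $G^\vee$. Our equivalence also depends on choices, and it is equivariant for a torus rather than for the full automorphism group considered in \cite{DFP}.

The category $\cC_G$ acts by Hecke operators on sheaves on a Hitchin fibration. One would like to construct $S$ by conjugating this action with a Fourier--Mukai transform, and there are two obstacles. First, the transform is needed on very singular Hitchin fibers. Second, the action is far from fully faithful: kernels on a Hitchin fibration see the singularities of the cameral curve everywhere, while $\cC_G$ sees only those over one point. The unwanted singularities occur in codimension one, so they cannot be discarded. We remove them instead by splitting off their contribution to the Poincar\'e sheaf wherever this is possible, and gluing the results.

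\subsection{Technical overview}
In Section \ref{sec:hitchin} we single out an open subset $B$ of the Hitchin base whose complement has large codimension. We show that the singularities of the Hitchin fibration over $B$ are products of local factors, each depending only on a finite jet (Propositions \ref{prop:product} and \ref{prop:local}).

In Section \ref{sec:poincare} we prove that the Poincar\'e sheaf $\cP$ is Cohen--Macaulay over $B$ (Theorem \ref{thm:cm}). The key step takes place in characteristic $p$. There the transform of the $p$th power of the polarization is recovered from the Azumaya algebra of differential operators, and is therefore locally free. It follows that $\cP$ defines an equivalence (Proposition \ref{prop:fm}).

From then on the curve is $\bP^1$, and Higgs fields have a pole of large order $N$ at infinity. In Section \ref{sec:hecke} we use loop rotation to compare local and global cohomology. We also show that the transforms of the basic Wilson lines come from $\cC_G$ (Proposition \ref{prop:thooft}).

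Section \ref{sec:bimodule} contains the gluing construction. It produces a $(\cC_G,\cC_{G^\vee})$-bimodule with a distinguished object, on which both categories act fully faithfully in the limit $N\to\infty$ (Proposition \ref{prop:bimodule}). In Section \ref{sec:duality} we show that the two orbits of this object coincide, which gives $S$. We then prove t-exactness and compute the labels.

\subsection{Relations to existing literature}
The closest earlier result is that of Dhillon, Fedorov, and Pantev \cite[Thm. 1.3]{DFP}. For every reductive group they construct a monoidal equivalence over the locus of smooth cameral covers, where the duality is a Cartier duality of classical group stacks. Theorem \ref{thm:main} includes all singular and nonreduced cameral covers, as well as the derived structure. Liang \cite{Lia} constructed the coherent Satake functor in type $A$.

The global duality over smooth cameral curves is due to Donagi and Pantev \cite{DP} and to Chen and Zhu \cite{CZ}. Arinkin \cite{Ari} extended it to integral spectral curves for $GL_n$, and Toda \cite{Tod} goes further in type $A$. For general groups, Arinkin and Fedorov \cite{AF} construct a partial transform. Our passage from Theorem \ref{thm:cm} to Proposition \ref{prop:fm} follows the dimension count in \cite{Ari,AF}. The use of differential operators in characteristic $p$ to produce vector bundles and equivalences goes back to \cite{BB,Kal,Tra}. The gluing construction is suggested by the factorization formalism of Beilinson and Drinfeld. The limit over $N$ is taken along an ultrafilter, as in Scholze's form of patching.

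\section{Conventions}\label{sec:conv}

We follow \cite{CWig,CWtm} for coherent sheaves on ind-geometric stacks, and work over $\C$ except in Section \ref{sec:flat}.

\begin{itemize}
\item Categories of complexes are stable $\infty$-categories. A sheaf is an object of the standard heart, and MCM means maximal Cohen--Macaulay. In Sections \ref{sec:bimodule} and \ref{sec:duality} all functors are derived.

\item $G$ is as in Theorem \ref{thm:main}, so $G^\vee$ is its simply connected cover. We write $Z$ for the center of $G^\vee$, and set $\Omega=\pi_1(G)$ and $\Lambda=X_*(T)=X^*(T^\vee)$. The roots form $\Phi\subset\Lambda$, and $\theta$ is the highest root. We write $\chi:\fg\to\fc=\fg/\!/G$ for the quotient map, $\Delta$ for the discriminant, and $J$, $J^\vee$ for the regular centralizers.

\item We set $\cO=\C[[z]]$, $\cK=\C((z))$, and $\fY=\fg_\cO/G_\cO$. We write $\fY_m$ for the truncation of $\fY$ modulo $z^m$. With $\cR=\cR_G$, the stack $\cR/G_\cO$ is the derived self-product of $\fY$ over $\fg_\cK/G_\cK$, and $i:\fY\to\cR/G_\cO$ is its unit. The reduced preimages of $\Gr_\lambda$ and of its closure are $\cR_\lambda$ and $\cR_{\le\lambda}$. The former is a vector bundle over $\Gr_\lambda$, and $\cR_{\le \lambda}/G_\cO$ is pulled back from a stack which is projective over some $\fY_m$.

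\item $\bT$ is the product of the loop rotation torus and the double cover of the torus scaling $\fg$. The coefficient of $z^k$, as a function on $\fg_\cK$, has loop weight $k$. We let $\cC_G\subset\Coh^{G_\cO\rtimes\bT}(\cR)$ consist of the objects whose scaling weights over $\Gr_\lambda$ lie in $\frac12\dim\Gr_\lambda+\Z$. This places the half-integer shifts of \cite{CW2} in the scaling weight; compare \cite[Rem. 1.2(ii)]{DFP}.

\item We use the following results of \cite{CW2}. The category $\cC_G$ is rigid. The Koszul-perverse t-structure is bounded and local over $\Gr$, and its heart has finite length. Convolution is t-exact and duals preserve the heart. The simple objects with label $(\lambda,\mu)$ differ by shifts. They are supported on $\cR_{\le\lambda}$, and restrict on $\cR_\lambda$ to shifts of the vector bundle attached to the irreducible representation of the Levi $L_\lambda$ with extremal weight $\mu$. Labels are taken modulo the diagonal action of $W$.

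\item A representation $V$ of $G$ also denotes the associated bundle on $\fY$ and its image in $\cC_G$, the Wilson line. Convolution with $V$ on the left or right tensors with the pullback of this bundle from the corresponding copy of $\fY$.
\end{itemize}

\section{Hitchin fibrations}\label{sec:hitchin}

We first fix the open subset of the Hitchin base over which we work. We then isolate the local factors of the fibration (Proposition \ref{prop:product}) and show that they can be transported from one curve to another (Proposition \ref{prop:local}).

\subsection{Definitions}
Let $X$ be a smooth projective curve, and $L$ a line bundle of large degree with a chosen square root. We assume that $L=\omega_X$ or $X=\bP^1$. Set $A=H^0(X,\fc_L)$. If $\Delta(a)\neq0$, let $e(a)$ be the total multiplicity of the multiple zeros of $\Delta(a)$. We define an open subset
$$B=\{a\in A:\Delta(a)\ne0,\ 3e(a)<\deg L\}.$$
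Note that $A$ surjects onto the jets along any divisor of degree less than $\deg L$.

A zero of $\Delta(a)$ is a \emph{node} if the local monodromy of the cameral cover is trivial and exactly one pair of roots $\pm\alpha$ vanishes there, to first order. Let $\delta(a)$ be the sum of the dimensions of the affine Springer fibers of $a$.

\begin{Lemma}\label{lem:base}
The cameral curves over $B$ are integral, and the codimension of $A\setminus B$ tends to infinity with $\deg L$. If $b\in B$ has codimension $c$ then $\delta(b)\le c$, with equality only if all multiple zeros are nodes. The locus of points with a node is irreducible.
\end{Lemma}
\begin{proof}
Let $W'$ be the monodromy group of a component of the cameral curve, and let $\Phi'=\{\alpha:s_\alpha\notin W'\}$. The product of the roots in $\Phi'$ descends to a section of $L^{|\Phi'|}$. This section divides $\Delta(a)$ and does not vanish at simple zeros. So $e(a)\ge|\Phi'|\deg L$, which forces $W'=W$.

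If $e(a)>k^2$, then $\Delta(a)$ has $k$ distinct multiple zeros or a zero of order $k$. A multiple zero imposes two conditions on jets, and a zero of order $k$ imposes at least $k/|\Phi|$. Letting a point move lowers the count by one. This gives the second claim.

By \cite[Thm. 8.2.2]{GKM}, a root valuation stratum of $\fc_\cO$ is irreducible of codimension $\delta+\mathrm{rk}(1-w)+n$. Here $w$ is the local monodromy, and $n$ is the codimension of the corresponding stratum in the twisted Cartan. The only strata with $\mathrm{rk}(1-w)+n=1$ are those of simple zeros and of nodes. The remaining claims follow by surjectivity onto jets.
\end{proof}

Let $f:M\to B$ and $M^\vee\to B$ be the stacks of $L$-twisted Higgs bundles for $G$ and $G^\vee$. The Kostant sections identify their regular loci with the stacks $P$ and $P^\vee$ of $J$- and $J^\vee$-torsors. Given Lemma \ref{lem:base}, the following facts are standard \cite[Sec. 4, 6.1]{Ngo}, \cite[Sec. II]{Fal}.
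\begin{enumerate}
\item $M$ is a smooth scheme with components $M^\gamma$, $\gamma\in\Omega$. Each is flat and projective over $B$, with integral fibers of some dimension $d$. The stack $M^\vee$ has integral fibers, and is a $Z$-gerbe over an \'etale $H^1(X,Z)$-cover of $M^0$. The positive generator $\cL$ of $\Pic(\Bun_{G^\vee})$ is relatively ample on this cover.
\item $P$ is smooth over $B$, is dense in every fiber of $M$, and acts on $M$ with affine stabilizers. The affine part of $P_a$ has dimension $\delta(a)$. In particular, $\omega_{M/B}$ is pulled back from $B$.
\item At a Higgs bundle which is regular except at one node, $f$ is smoothly equivalent to $(x,y)\mapsto xy$. If the only multiple zero is a node, then $P^0_a$ is an extension of an abelian variety by $\Gm$. The fiber $M^0_a$ is then obtained from the associated $\bP^1$-bundle by gluing its two boundary sections along a translation. All other fibers over points of codimension at most one are smooth.
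\end{enumerate}
Thus $M\times_BM^\vee$ is a normal local complete intersection, smooth in codimension two. Its singular points of codimension three are conifold points $xy=x'y'$.

\subsection{Local factors}
The group stack $BJ$ acts on $\fg/G$ over $\fc$. Let $\bar\fg$ be the quotient 2-stack. It is the same for $G$ and $G^\vee$, and its regular locus is $\fc$.

Let $U\to A$ be \'etale with image in $\{\Delta\ne0\}$. Let $I,D\subset X\times U$ be disjoint closed subsets whose union contains the zeros of $\Delta$. We write $Y_D\to U$ for the stack of sections of $\bar\fg_L$ over the complement of $I$ which lift the given section of $\fc_L$. We define $Y_I$ symmetrically.

\begin{Proposition}\label{prop:product}
The stack of Higgs bundles over $U$ is a $P$-torsor over $Y_I\times_UY_D$, and likewise for $G^\vee$. In particular $Y_D=M^D/P$, where $M^D$ is the locus of Higgs bundles which are regular along $I$.
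\end{Proposition}
\begin{proof}
This is Ng\^o's product formula in families. Since $\bar\fg=\fc$ away from $\Delta$, gluing identifies $Y_I\times_UY_D$ with the stack of sections over all of $X$. The lifts of such a section to $\fg_L/G$ are the trivializations of a $J$-gerbe. They form a smooth stack because $H^2(X,\Lie J)=0$. It has nonempty geometric fibers because $H^2(X,J)=0$, by Tsen's theorem for the generic torus.
\end{proof}

We call $D$ \emph{small} at $a\in U$ if the multiple zeros lying in $D$ have total multiplicity less than $\frac13\deg L$.

\begin{Proposition}\label{prop:local}
Let $(X,L,U,D)$ and $(X',L',U',D')$ be as above, and small at $a$ and $a'$. Suppose the multiple zeros in $D_a$ and $D'_{a'}$ correspond, and that in local coordinates and trivializations at these zeros $a\equiv a'$ modulo $\Delta(a)^3$. Then $Y_D$ and $Y_{D'}$ become isomorphic over a scheme which is smooth over $U$ and $U'$ and has a point over $(a,a')$.
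\end{Proposition}
\begin{proof}
Simple zeros can be ignored, since every Higgs field is regular there. Near each multiple zero, \'etale locally on $U$, the discriminant is a unit times a monic polynomial $q$. Recording each $q$ and the jet modulo $q^3$ maps $U$ to the scheme of tuples of pairs $(q,c)$, where $c\in\fc[z]/q^3$ and $(\Delta(c))=(q)$. This map is smooth by surjectivity onto jets. The same holds for $U'$, and we pass to the fiber product. We then have sections $c\equiv c'$ modulo $\Delta(c)^3$ on the henselization along $q=0$. By excision, it suffices to identify the pullbacks of $\bar\fg$ along $c$ and $c'$.

Let $v_j:\fg\to\fg$ be the gradients of the basic invariants. By Kostant's theorem they are a basis of the module of covariants. Put $\psi(x)=x+\Delta(c)\sum g_jv_j(x)$. If $\chi(x)=c$, then
$$\chi(\psi(x))=c+\Delta(c)\Gamma g+\Delta(c)^2Q(g).$$
Here $\Gamma$ is the Gram matrix of the $v_j$, whose determinant is $\Delta(c)$, and $Q$ has order at least two. Write $c'-c=\Delta(c)^3h$. By Hensel's lemma, the equation $g+\Gamma^{\mathrm{adj}}Q(g)=\Delta(c)\Gamma^{\mathrm{adj}}h$ has a unique solution divisible by $\Delta(c)$. This gives a $G$-equivariant map $\psi:\chi^{-1}(c)\to\chi^{-1}(c')$. By uniqueness, the map obtained by exchanging $c$ and $c'$ is inverse to it. It preserves centralizers, hence the actions of $BJ$.
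\end{proof}

By Lemma \ref{lem:base}, any finite collection of jets occurs at a point of $B$ for $L=\omega_X$, once the genus is large.

\section{The Poincar\'e sheaf}\label{sec:poincare}

We now extend the Poincar\'e bundle over $B$ and prove that the extension is Cohen--Macaulay (Theorem \ref{thm:cm}). This lets us factor it into local contributions, and implies that it defines an equivalence (Proposition \ref{prop:fm}).

\subsection{Definitions}
Over the locus where $\Delta(a)$ has simple zeros, $P$ and $P^\vee$ are dual Picard stacks \cite{DP}, \cite[Sec. 3]{CZ}. Let $\cP$ be their Poincar\'e biextension. Let $\tilde y$ be a point of the cameral curve over $y\in X$, and let $\mu\in\Lambda$. These define a Hecke modification $u_\mu\in P$. They also define a character of $J^\vee_y$, hence a line bundle $\cW_\mu$ on $P^\vee$. The duality is characterized by isomorphisms
\begin{equation}\label{eq:aj}
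\cP|_{u_\mu\times P^\vee}\cong\cW_\mu
\end{equation}
in families over the cameral curve.

For $u\in P^\vee$, write $\cP_u$ for the line bundle on $P^\vee$ defined by the image of $u$ in $P$. Then, for a fixed sign,
\begin{equation}\label{eq:pol}
t_u^*\cL\ot\cL^{-1}\cong\cP_u^{\pm1}.
\end{equation}
Indeed, both sides define homomorphisms of abelian varieties. So it suffices to compare their $2h$th powers at the points $u_\mu$, where $h$ is the Coxeter number. Now $\cL^{-2h}=\det R\Gamma(X,\fg_E)$, and the modification $u_\mu$ changes this by the line bundle of weight $\pm\sum_\alpha\langle\alpha,\mu\rangle\alpha=\pm2h\mu$.

We also write $\cP$ for the reflexive extension to $M\times_BM^\vee$ which is trivialized along the Kostant section of $M^\vee$. Its dual is $\cP^{-1}$. The fibers are integral, so (\ref{eq:pol}) and the biextension identities for the actions of $P$ and $P^\vee$ extend over $B$. If $X=\bP^1$, the restriction of $\cP$ to $M^0\times_BM^\vee$ is pulled back from a symmetric sheaf on $M^0\times_BM^0$.

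\begin{Theorem}\label{thm:cm}
The sheaf $\cP$ is MCM. Consequently it is flat over $M$ and over $M^\vee$.
\end{Theorem}

The proof will use a principally polarized model. By (\ref{eq:pol}), the polarization $\cL$ has kernel $H^1(X,Z)$. Rigidify $\Bun_{G^\vee}$ along $Z$, and divide by a maximal isotropic subgroup of this kernel. The result is a finite \'etale cover of $\Bun_G^0$ to which $\cL$ descends. Let $\sM\to M^0$ be the induced cover, with regular locus $\sP$. Then $\cL$ is a principal polarization of its generic fiber. The Poincar\'e sheaf on $\sM\times_B\sM$ agrees with $\cP$ after pullback to $M^\vee\times_BM^\vee$, and we denote it by $\cP$ as well.

At a conifold point the two branches of the first factor are canonically matched with those of the second, by Proposition \ref{prop:product}. The product of two matching branches defines a canonical generator of the local class group $\Z$.

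\begin{Lemma}\label{lem:node}
Over points of $B$ of codimension at most one, $\cP$ identifies $\sP$ with $\Pic^\tau(\sM/B)$. The class of $\cP$ is $1$ at all conifold points, or $-1$ at all of them.
\end{Lemma}
\begin{proof}
By the description of the nodal fibers, $\Pic^\tau$ is a semiabelian scheme over these points. The isomorphism on generic fibers therefore extends \cite[Prop. I.2.7]{FC}.

The class $n$ is constant because the nodal locus is irreducible. Suppose $n\neq\pm1$, and choose $k\ge2$ dividing $n$. Make a base change ramified to order $k$ along the nodal divisor, with uniformizer $s$. Take a section $u$ through the singular locus with $(x,y)=(s,s^{k-1})$. The reflexive restriction of $\cP$ to $u\times\sM$ has class $n=0$ in the class group $\Z/k$ of $x'y'=s^k$. It is thus invertible, so $u$ is a section of $\Pic^\tau=\sP$. This is a contradiction.
\end{proof}

\subsection{Flatness}\label{sec:flat}
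The main step toward Theorem \ref{thm:cm} is the following.

\begin{Proposition}\label{prop:flat}
If $L=\omega_X$, then $\cP$ and $\cP^{-1}$ are flat over both factors of $\sM\times_B\sM$.
\end{Proposition}
\begin{proof}
By symmetry we treat $\cP^{-1}$ and the first factor. Spread everything out over a finitely generated subring of $\C$. We include Lemma \ref{lem:node}, and the vanishing $R^{>0}f_*\cL=0$ given by Kodaira's theorem. Finitely many Hilbert polynomials occur among the fibers of $\cP^{-1}$. For $j$ beyond a uniform bound their values at $j$ are distinct, and compute the fiber dimensions of $\pr_{1*}(\cP^{-1}\ot\pr_2^*\cL^j)$. It therefore suffices to show that
\begin{equation}\label{eq:goal}
\pr_{1*}(\cP^{-1}\ot\pr_2^*\cL^p)
\end{equation}
is locally free at a general geometric point of large characteristic $p$. We work over such a point, and identify schemes with their Frobenius twists.

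\emph{Step 1: quantization.} The variety $\sM$ is open in the cotangent stack of our cover of $\Bun^0_G$. Crystalline differential operators twisted by $\omega^{1/2}$ define an Azumaya algebra $\cD$ of rank $p^{2d}$ on $\sM$ \cite{BB}, \cite[App. B]{CZ}. Inducing the line bundle $\cL$ gives a right $\cD$-module $\cV$. The Rees construction extends $\cD$ and $\cV$ to $\Gm$-equivariant vector bundles on $\sM\times\bA^1$. Their fibers at $\hbar=0$ are $\Fr_*\cO$ and $\Fr_*\cL$. We claim the following for every $a\in B$ of codimension at most one.
\begin{enumerate}
\item[(a)] $H^{>0}(\sM_a,\cV)=0$, and $H^0(\sM_a,\cV)$ generates $\cV$ over $\cD$ at the generic point of $\sM_a$.
\item[(b)] If $a$ is generic, then $\cD$ is a homogeneous bundle on $\sM_a$. Moreover $H^{>0}(\sM_a,\cV\ot N)=0$ for all $N\in\Pic^0$, and $\mathrm{ch}\,\cV=p^{2d}e^{\cL/p}$ numerically.
\item[(c)] If $a$ is nodal and $C\cong\bP^1$ is a ruling of the normalization of $\sM_a$, then $H^1(C,\cD)=0$.
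\end{enumerate}

These conditions are open and $\Gm$-invariant in $(a,\hbar)$. At $\hbar=0$, condition (a) holds for all $a\in B$, and (b) holds on all smooth fibers. Indeed, $\Fr_*\cL|_{\sM_a}$ is filtered by Frobenius pushforwards of $\cL|_{\sM_a}$, and likewise for $\cO$. For (c), note that $H^1(C,\Fr_*\cO)$ is $H^1$ of the structure sheaf of a thickening of $C$. This sheaf is filtered by quotients of symmetric powers of the conormal bundle of $C$. That bundle is an extension of a trivial bundle by $\cO(2)$, so $H^1$ vanishes.

The nodal divisor is conic, so this proves (b) and (c). If (a) failed at $\hbar=1$, it would fail along an invariant divisor of $B\times\bA^1$ missing $B\times0$. The homogeneous equation of this divisor would restrict to a unit on $B\times0$. This is impossible, because $A\setminus B$ has codimension at least two.

\emph{Step 2: the splitting bundle.} Over the locus of simple zeros, the multiplicative splittings of $\cD$ form a $P^\vee$-torsor. Chen and Zhu show that it extends to a torsor over the whole Hitchin base \cite[Sec. 1.2]{CZ}. The twist by $\omega^{1/2}$ does not change the Brauer class. Hence, \'etale locally on $B$, the algebra $\cD$ splits on a dense open subset of $\sM$. Since $\sM$ is regular, it then splits everywhere. Over a connected \'etale neighborhood $U$ we may thus write
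$$\cD=\mathcal End(\cE_0),\qquad\cV=\mathcal Hom(\cE_0,\cE),$$
where $\cE_0$ and $\cE$ are vector bundles of rank $p^d$.

By \cite{BD}, the coordinates on $A$ are the symbols of commuting global twisted differential operators. We may assume these were spread out. Since $\Gamma(\sM,\cO)=\cO(A)$, they freely generate $\Gamma(\sM,\cD)$. Its spectrum $\Sigma$ is therefore an affine space, finite and flat of degree $p^d$ over $A$. The sheaf $\cD$ has rank $p^d$ on the integral scheme $\sM\times_A\Sigma$. So $\cE_0$ is an MCM sheaf of rank one on $\sM_U\times_A\Sigma$, and is flat over $\Sigma_U$. It is invertible over the smooth fibers.

We claim it is also invertible over a nodal point $a$ of codimension one. Along the double locus it has the form $(x,s^j)$ on $xy=s^k$. If $0<j<k$, its fiber is $\nu_*N$, where $\nu$ is the normalization and $N$ is a line bundle. The vector bundle $\cE_0|_{\sM_a}$ then has $\nu_*N$ as a quotient and as a subsheaf. On a general ruling, adjunction gives nonzero maps $\cE_0|_C\to N|_C$ and $N|_C\to\cE_0|_C(-2)$. So two summands of $\cE_0|_C$ differ in degree by at least two, contradicting (c).

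On the geometric generic fiber, $\cE_0$ is a sum of iterated self-extensions of line bundles. By (b) these line bundles share one class $\eta$ in the N\'eron--Severi group. The class $p^d\eta$ of $\det\cE_0$ is defined over $k(U)$. Hence so is the homomorphism to the dual abelian variety attached to $\eta$, and therefore so is a line bundle of class $2\eta$. As $p$ is odd, $\eta$ itself is represented over $k(U)$. Twisting $\cE_0$ and $\cE$, we may assume $\eta=0$. By Lemma \ref{lem:node}, over points of codimension at most one $\cE_0$ is now classified by a map $\rho:\Sigma_U\to\sP$.

\emph{Step 3: the transform.} Put $\cN=\pr_{2*}(\pr_1^*\cE\ot\cP^{-1})$. On the generic fiber $\mathrm{ch}\,\cE=p^de^{\cL/p}$. By (b), no twist of $\cE$ by $\Pic^0$ has higher cohomology, as one sees by considering the top nonzero degree. Mukai's formula for the Chern character shows that $\cN$ has rank one and class $-p\cL$. Being reflexive, $\cN$ is a line bundle. Evaluation gives a map of reflexive sheaves of rank $p^d$,
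$$\phi:\cE^\vee\to\pr_{1*}(\cP^{-1}\ot\pr_2^*\cN^{-1}).$$
It is an isomorphism on the generic fiber by Fourier inversion.

Let $x$ be the generic point of a fiber $\sM_a$ of codimension one. By (a), the formation of $\cN$ commutes with base change near $\rho(\Sigma_a)$. By duality for the finite scheme $\Sigma_a$, every map $\cE_0\to\cE$ on $\sM_a$ is then obtained from the evaluation map $\cP\ot\cN\to\cE$ by restriction along $\rho$. So if $\xi\in\cE^\vee\ot k(x)$ is killed by $\phi$, it kills the images of all such maps. By (a) this forces $\xi=0$. Thus $\phi$ is an isomorphism in codimension one, hence everywhere.

Finally, write $\cN^{-1}=\cL^p\ot N$, where $N$ is numerically trivial on fibers. In codimension one $N$ is classified by a section $v$ of $\sP$. Translation by $v$ is an isomorphism in codimension one which carries $\cL$ to the relatively ample bundle $\cL\ot N^{\pm1}$. It therefore extends to an automorphism of $\sM_U$. Up to this automorphism and a line bundle, the target of $\phi$ is (\ref{eq:goal}).
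\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cm}]
First let $L=\omega_X$, and work on $\sM\times_B\sM$. We use the duality argument of \cite{HO}. Let $\zeta$ be a generic point of the non-MCM locus, and let $n$ be its codimension. Let $x\in\sM$ and $b\in B$ be its first projections, of codimensions $m$ and $c$. The point $x$ is not regular, so $m\ge c+1$. The locus is invariant under $\sP$ acting on the second factor, so $n-m\le\delta(b)\le c$.

By Proposition \ref{prop:flat}, both $\cP$ and $\cP^{-1}$ have depth at least $m$ at $\zeta$. They are MCM on the punctured spectrum. Hence $H^j_\zeta(\cP)$ is dual to $H^{n+1-j}_\zeta(\cP^{-1})$ for $2\le j\le n-1$. If $n+1<2m$, one of each pair vanishes and $\cP$ is MCM. Otherwise $\delta(b)=c$ and $m=c+1$. Then all multiple zeros are nodes, and $x$ is nonregular at exactly one of them. So $\zeta$ is at worst a conifold point, where the classes $\pm1$ are MCM. Either case is a contradiction.

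On a local complete intersection, a Weil divisor which is Cartier in codimension three is Cartier \cite[XI, 3.13]{SGA2}. So by Lemma \ref{lem:node}, the local isomorphism class of $\cP$ is determined up to dualizing by the stack $M/P$. The case $X=\bP^1$ now follows from Proposition \ref{prop:local}.
\end{proof}

\subsection{Local Poincar\'e sheaves}\label{sec:localP}
From now on $X=\bP^1$ and $L=\cO(N\infty)$, with $N$ even. The torus $\bT$ acts on all the spaces above, compatibly with $\cP$.

For $(U,D)$ over $B$, the local isomorphism class of $\cP$ on $M^D\times_UM^{\vee D}$ is invariant under $P\times P^\vee$. It defines a smooth-local divisor class $\vartheta_D$ on $Y_D\times_UY_D$. This is the unique class with the prescribed sign at every conifold point. By Proposition \ref{prop:local}, such a class exists and is MCM whenever $D$ is small, even if $U$ does not lie over $B$.

The reflexive sheaves of class $\vartheta_D$ form a $\Gm$-gerbe $\alpha_D$, which carries a tautological twisted sheaf $\cP_D$. This sheaf is MCM and flat over $U$. By uniqueness of the class, the pair $(\alpha_D,\cP_D)$ is compatible with restriction from one such family to another. For the same reason, tensor product gives isomorphisms
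\begin{equation}\label{eq:fact}
\alpha_D\boxtimes\alpha_{D'}\cong\alpha_{D\sqcup D'},\qquad\cP_D\boxtimes_U\cP_{D'}\cong\cP_{D\sqcup D'}.
\end{equation}
They are coherently associative and commutative, since they come from operations on ordinary sheaves. On $M_U\times_UM^\vee_U$ the sheaf $\cP$ trivializes $\alpha_I\ot\alpha_D$. There we regard $\cP_I$ as an $\alpha_D^{-1}$-twisted sheaf satisfying $\cP_I\ot\cP_D=\cP$.

\subsection{The Fourier--Mukai transform}
A representation $V$ of $G^\vee$ defines a bundle on $M^\vee$ by evaluation at $0$. With indices referring to $M\times_BM^\vee\times_BM$, put
$$K_V=R\pr_{13*}(\cP_{12}\ot V\ot\cP_{32}^{-1}\ot\omega_{M^\vee/B})[d].$$

\begin{Proposition}\label{prop:fm}
$K_V$ is a Cohen--Macaulay sheaf of dimension $\dim M$, with no associated point at which $\Delta$ vanishes at $z=0$. The kernel $\cP$ defines a $B$-linear equivalence between $\Coh(M)$ and $\Coh(M^\vee)$, and $K_V*\cP\cong\cP\ot V$.
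\end{Proposition}
\begin{proof}
We first bound the support. Fix $a$, and let $Q$ be the neutral component of the group of $J^\vee$-torsors trivialized at $0$. For $m,m'\in M_a$, the line bundle $\cP_m\ot\cP_{m'}^{-1}$ on $Q$ defines a central extension of $Q$. This extension acts with central weight one on each cohomology group of the fiber of $K_V$ at $(m,m')$. If the fiber is nonzero, taking a determinant shows that the line bundle is torsion.

The restriction of $\cL$ to $Q$ is pulled back from an ample bundle on the abelian quotient \cite[Ch. XI]{Ray}. So by (\ref{eq:pol}), the $u\in P_a^0$ for which $\cP_u|_Q$ is torsion form a countable union of cosets of the affine part. Let $F$ be a component of the fiber of the support over $m$. It follows that the action map $P^0_a\times F\to M_a$ has fibers of dimension at most $\delta(a)$. Thus $\dim F\le\delta(a)$, and $F$ meets $P_a$ in case of equality. By Lemma \ref{lem:base}, the support has codimension at least $d$ in $M\times_BM$.

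The sheaf $\cP_{12}\ot\cP_{32}^{-1}$ is MCM by Theorem \ref{thm:cm}. Hence $K_V$ lies in degrees $\le0$, and its dual lies in degrees $\le d$. With the bound on the support, this makes $K_V$ a Cohen--Macaulay sheaf of codimension $d$. Each component of its support lies over a point $a$ of codimension $\delta(a)$, and meets $P_a\times P_a$ in fibers of dimension $\delta(a)$. The closure of such a point $a$ is invariant under $SL_2$ acting on $X$. So $\Delta(a)$ does not vanish at $0$.

Now take $V=\C$. By \cite{Kol}, $Rf_*\cO_{M^0}$ is the sum of its cohomology sheaves, and these are torsion free. The map $\Lie P\to R^1f_*\cO_{M^0}$ is an isomorphism in codimension one by Lemma \ref{lem:node}, hence everywhere. It follows that $P^0_a\to\Pic(M^0_a)$ has finite kernel for all $a$. The fiber of the sheaf $K_\C$ at $(m,m')$ is dual to $\Hom(\cP_m,\cP_{m'})$. So no component lies over a point with $\delta(a)>0$. Generically $K_\C$ is the structure sheaf of the diagonal, so it is a line bundle on the diagonal. The counit to the structure sheaf is surjective, hence an isomorphism.

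The functor $\Coh(M)\to\Coh(M^\vee)$ is therefore fully faithful. Locally on $B$ its left and right adjoints agree, so its image is a direct factor. Each $Z$-weight component of $\Coh(M^\vee)$ is indecomposable and meets the image. The remaining claims follow.
\end{proof}

\section{Hecke stacks}\label{sec:hecke}

We now relate $\cC_G$ to the Hitchin fibration. We show that for large $N$ they have the same cohomology in bounded degree and weight (Proposition \ref{prop:compare}). We then show that the basic kernels $K_V$ come from $\cC_G$ (Proposition \ref{prop:thooft}).

\subsection{Local and global cohomology}
Restriction to the formal disc at $0$ defines $M\to\fY$. Put $H=M\times_\fY\cR/G_\cO$. This is the self-product of $M$ over the derived stack of Higgs bundles on $X\setminus0$. Coherent complexes on $\fg_\cO$ are perfect, so $M\to\fY$ has stable coherent pullback \cite[Sec. 4.3]{CWtm}. By base change, pullback is a monoidal functor $\cC_G\to\Coh^\bT(H)$. It commutes with $i^!$ by \cite[Sec. 6.2]{CWtm}. We omit it from the notation. Everything in this subsection also holds for $G^\vee$, except the closed immersion in Lemma \ref{lem:units}.

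\begin{Proposition}\label{prop:compare}
Fix $m$ and $c$. The following hold for $N\gg0$.
\begin{enumerate}
\item Each $M^\gamma\to\fY_m$ is smooth and surjective, with irreducible fibers.
\item For every $V\in\Rep G$ and $j\le c$, the loop weights of $H^j(M^\gamma,V)$ are nonnegative. The map $H^j(\fY,V)\to H^j(M^\gamma,V)$ is an isomorphism in loop weights at most $c$.
\end{enumerate}
\end{Proposition}
\begin{proof}
The obstruction space for smoothness is dual to the space of sections of $\fg_E(m-N-2)$ which commute with the Higgs field. Such a section is nilpotent for degree reasons and generically semisimple, hence zero.

Fix a large $k$. Let $\Bun^+\subset\Bun^\gamma_G$ be the open substack where $h^1(\fg_E)\le k$, and let $M^+$ be the stack of all Higgs bundles over it. For $N\gg0$ this is a vector bundle over $\Bun^+$ which surjects onto jets. So $M^+\setminus M$ has codimension greater than $k$, as in Lemma \ref{lem:base}. The same holds for $M^\gamma\setminus M^+$, because the locus with underlying bundle $E$ has codimension
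$$h^1(\fg_E)-h^1(\fg_E\ot L)\ge\min(h^1(\fg_E),N).$$
It therefore suffices to prove the remaining claims for $M^+$. For (1) they are clear.

Each $E$ has a lift of loop rotation which is trivial on the fiber at $0$. Functions on $\mathrm{Aut}(E)\subset G_\cO$ have nonnegative weights for this lift. The normal space $H^1(\fg_E)$ is a quotient of $\fg_\cK/\fg_\cO$, so it has positive weights. Filtering by local cohomology along the strata gives the following. If the fibers of a vector bundle on $\Bun^+$ have weights at least $w$, then so does its cohomology.

We apply this to $V\ot\Sym\,H^0(\fg_E\ot L)^*$. It gives nonnegativity. It also shows that in weights at most $c$ we may replace $H^0(\fg_E\ot L)$ by its quotient modulo $z^{c+1}$, which is pulled back from $BG_\cO$. Finally, $\Bun_G^\gamma\to BG_\cO$ induces isomorphisms on cohomology with coefficients in any representation. Indeed, its fiber is a component of the thick affine Grassmannian, which has $R\Gamma(\cO)=\C$ \cite[Sec. 5]{Kas}.
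\end{proof}

We apply Proposition \ref{prop:compare} to the following filtration.

\begin{Lemma}\label{lem:filt}
For $F\in\cC_G$, the complex $i^!F$ has an exhaustive increasing filtration with quotients $V_j\ot\cO_\fY[-n_j]$, $j\ge1$. Here the $V_j$ are finite-dimensional representations of $G\times\bT$ whose loop weights tend to infinity, and the $n_j$ are bounded below.
\end{Lemma}
\begin{proof}
First forget $G_\cO$-equivariance. Near the base point, embed a Schubert variety supporting $F$ in an affine space with coordinates $\xi$ of negative loop weight. The local cohomology $F'$ of $F$ along $\xi=0$ is filtered by copies of the Koszul complex of $\xi$ on $F$, multiplied by monomials in $\xi^{-1}$. This Koszul complex is coherent on $\fg_\cO$, hence perfect. The normal complex of $i$ has $\fg_\cK/\fg_\cO$ in degrees $0$ and $1$. So $i^!F$ is computed by a Koszul complex with underlying module
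$$F'\ot\Sym\big((\fg_\cK/\fg_\cO)[-1]\oplus(\fg_\cK/\fg_\cO)[-2]\big).$$
Thus $i^!F$ has a free model whose generators have degrees bounded below and weights tending to infinity.

Its part of lowest loop weight is a perfect complex on $\fg/G$. The congruence subgroup of $G_\cO$ lowers weights, so the pullback of this complex to $\fY$ maps equivariantly to $i^!F$. The cone has a model of the same kind, with larger lowest weight. We iterate, and take minimal resolutions on $\fg/G$.
\end{proof}

By rigidity, it follows that each $\Hom^j$ in $\cC_G$ is finite-dimensional.

\begin{Lemma}\label{lem:units}
Fix a bound on pole orders at $0$, and let $N\gg0$. For $m\in M$, every automorphism of $m|_{X\setminus0}$ within this bound is central, and every infinitesimal one is zero. In particular, for fixed $\lambda$, the classical part of $H$ over $\overline{\Gr}_\lambda$ maps to $M\times_BM$ by a closed immersion.
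\end{Lemma}
\begin{proof}
An automorphism $g$ defines rational functions $\alpha(g)$ of bounded degree on the normalized cameral curve. At a simple zero of $\Delta$, the Higgs field is regular with a root vector as its nilpotent part. So $\alpha(g)=1$ at some point over each simple zero other than $0$. The number of these zeros grows with $N$, so $\alpha(g)=1$ identically. The infinitesimal case is the same.
\end{proof}

\subsection{'t Hooft kernels}
Where $\Delta$ is nonzero at $0$, the bundle $V$ on $M^\vee$ is locally a sum of the $\cW_\mu$, taken over the weights of $V$. By (\ref{eq:aj}), $K_V$ is there a sum of graphs of the modifications $u_\mu$. We normalize the sign of $u_\mu$ so that its graph lies over $\cR_\mu$. Propositions \ref{prop:fm} and \ref{prop:compare} and Lemma \ref{lem:units} now give the following.

\begin{Lemma}\label{lem:support}
Let $V$ be irreducible with highest weight $\lambda$, and let $N\gg0$. Then $K_V$ is a sheaf on the preimage of $\cR_{\le\lambda}$ in $H$, and is a line bundle over $\cR_\lambda$.
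\end{Lemma}

If $\mu$ is minuscule, let $V'_\mu$ be the irreducible representation with highest weight $\mu$. Let $V'_\theta$ be the two-term complex $d\chi:\fg\to\fc$ on $\fg_\cO/G^\vee_\cO$, placed in degrees $0$ and $1$.

\begin{Proposition}\label{prop:thooft}
For $\mu$ minuscule or equal to $\theta$, there are sheaves $T'_\mu\in\cC_G$ on $\cR_{\le\mu}$ with the following property. For infinitely many $N$, the isomorphisms $T'_\mu*\cP\cong\cP\ot V'_\mu$ all hold on $M^0\times_BM^\vee$.
\end{Proposition}
\begin{proof}
Let $K'$ be the kernel attached to $V'_\mu$. For $\mu=\theta$ it is the fiber of a map from $K_\fg$ to $\mathrm{rk}\,\fg$ copies of the diagonal. On fibers at $(m,m)$, this map is dual to $\fc^*\to\Hom(\cP_m\ot\fg,\cP_m)$. The latter is injective because $d\chi$ is surjective on the regular locus. So in every case $K'$ is a Cohen--Macaulay sheaf. It has rank one on the preimage of the closure $\overline\cR_\mu$.

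We claim $\overline\cR_\mu$ is regular in codimension one. This needs checking only for $\mu=\theta$, over the base point of $\Gr$. Near that point, $\overline\Gr_\theta$ consists of the elements $\exp(v/z)$ with $v$ in the closure of the minimal nilpotent orbit. The condition on $x=\sum x_kz^k$ is $[v,x']=0$, where $x'=x_0+\frac12[v,x_1]$. The locus $v=0$ in $\overline\cR_\theta$ lies over the irreducible divisor $\Delta(x')=0$. A general point of this divisor is regular, and the nilpotent elements of its centralizer form a line. So $\overline\cR_\theta$ is a line bundle over this divisor there, which proves the claim.

Where $\Delta$ is nonzero at $0$, the sheaf $K'$ is pulled back from a line bundle on $\overline\cR_\mu$ which does not depend on $N$. By Proposition \ref{prop:compare}(1), over $M^0$ it is then determined by one integer for each prime divisor in the complement of this locus. Restrict $K'*\cP\cong\cP\ot V'_\mu$ to the Kostant section of $M^\vee$. This gives $R\pr_{1*}K'\cong E$, where $E$ is the vector bundle pulled back from the restriction of $V'_\mu$ to the Kostant slice. The resulting maps
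$$\pr_1^*E\to K'\to\pr_1^!E$$
bound each of these integers above and below, independently of $N$. So the integers are constant along an infinite set of $N$. They define a rank one reflexive sheaf $T'_\mu$ on $\overline\cR_\mu$ with pullback $K'$. Its scaling weights agree modulo $\Z$ with those of $E$, hence with $\frac12\dim\Gr_\mu$.
\end{proof}

\section{The bimodule}\label{sec:bimodule}

In this section we construct a bimodule in which only the singularities over $0$ contribute to morphisms. We compute these morphisms (Proposition \ref{prop:hom}) and lift the relations of Proposition \ref{prop:thooft}. We then identify the components of $M$ with one another (Proposition \ref{prop:bimodule}).

\subsection{Definitions}
Let $\widehat B$ be the formal completion of $H^0(X\setminus0,\fc_L)$ along $B$. The ambient space is the union of the Hitchin bases for the bundles $L(2n\cdot0)$. An \'etale map $U\to B$ extends uniquely to $\widehat U\to\widehat B$.

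Consider pairs $(U,D)$, where $U\to B$ is \'etale and
$$\{\Delta=0\}\cup\{0,\infty\}=I\sqcup D\subset X\times U$$
is a decomposition into closed subsets with $0\in I$ and $\infty\in D$. The stack $Y_D$ involves only $X\setminus I$, so it extends to a stack $\widehat Y_D$ over $\widehat U$. The subset $D$ remains small for each $L(2n\cdot0)$. So by Section \ref{sec:localP}, $\alpha_D$ and $\cP_D$ extend to $\widehat Y_D\times_{\widehat U}\widehat Y_D$.

The maps from $M_U$ and $M_U^\vee$ to $\widehat Y_D$ factor through Higgs bundles on $X\setminus0$. Hence the Hecke groupoids of $G$ and $G^\vee$ act on $M_U\times_{\widehat U}M_U^\vee$. The two actions commute and preserve the pullbacks of $\alpha_D$ and $\cP_D$. Convolution therefore makes
$$\Coh(M_U\times_{\widehat U}M^\vee_U,\alpha_D^{-1})$$
a $(\cC_G,\cC_{G^\vee})$-bimodule.

Let $\cB_{U,D}$ be the full subcategory of objects which remain bounded after tensoring with $\cP_{D\setminus D'}$, for every locally defined $D'\subset D$. It is a sub-bimodule by the projection formula. By (\ref{eq:fact}), these tensor products define a diagram of bimodule functors $\cB_{U,D}\to\cB_{U,D'}$.

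Chains $D_0\supset\dots\supset D_k$ are represented by a scheme $E_k$ which is affine and \'etale over $B$. It is a scheme of idempotents in a finite flat algebra, and it carries an action of $\bT$. We define
$$\cB_N=\mathrm{Tot}\big([k]\mapsto\cB_{E_k,D_k}^{\bT}\big).$$
The sheaves $\cP_I$, pushed forward from the classical fiber products, form an object $\cP_\bullet\in\cB_N$.

For a geometric point $a\in B$, let $D(a)$ consist of $\infty$ and all zeros of $\Delta(a)$ other than $0$. The purpose of the limit is the following property.

\begin{Lemma}\label{lem:fiber}
Let $\cH_{U,D}$ be quasi-coherent complexes on $M_U$, compatible with \'etale base change and functorial for $D\supset D'$. Then the restriction of $\lim\cH_{U,D}$ to $M_a$ is the restriction of $\cH_{U,D(a)}$.
\end{Lemma}
\begin{proof}
The degenerate chains are open and closed in $E_k$, and strict chains have bounded length. So the limit is a finite limit of pushforwards along affine maps, and it commutes with base change. Over $a$ it is indexed by a finite poset with initial object $D(a)$.
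\end{proof}

\subsection{Morphisms}
Write $\Hom_0$ for morphisms in $\cB_N$ between restrictions to $M^0$.

\begin{Proposition}\label{prop:hom}
Fix $F\in\cC_G$ and $j\in\Z$. For $N\gg0$, the map
$$\Hom^j(1,F)\to\Hom_0^j(\cP_\bullet,F*\cP_\bullet)$$
is bijective. Its target vanishes if $F$ is twisted by a character of loop weight at least $N$. The same holds for $\cC_{G^\vee}$.
\end{Proposition}

The proof will use a partial transform. The groupoid $M_U\times_{\widehat Y_D}M_U$ preserves $\alpha_D$. So coherent complexes on it with proper support act on twisted sheaves. The action of $\cC_G$ factors through pushforward along $h_D:H_U\to M_U\times_{\widehat Y_D}M_U$, naturally in $D$.

\begin{Lemma}\label{lem:partial}
The functor $K\mapsto K*\cP_I$ on such complexes is fully faithful.
\end{Lemma}
\begin{proof}
Put $Q=M_U\times_{\widehat U}U$, which maps to $Y_D$. The functor goes from $Q\times_{Y_D}M_U$ to $Q\times_UM_U^\vee$, and is linear over $Q$. By descent we may base change along the smooth cover $M^D\to Y_D$.

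Off $I$, a point of $M^I$ is a $J$-torsor, by which we can twist a point of $M^D$. Off $D$ the roles are reversed. These twists glue to an addition map $M^D\times_UM^I\to M_U$. By Proposition \ref{prop:product}, it identifies $M^D\times_UM^I$ with $M^D\times_{Y_D}M_U$.

On $M^D\times_UM^I\times_UM^\vee_U$, the pullback of $\cP$ along addition is $\cP_{13}\ot\cP_{23}$. Indeed, both are MCM, and they agree over $P\times_UP$. The sheaf $\cP_{13}$ trivializes $\alpha_D$, and in this trivialization $\cP_I=\cP_{23}$. So after base change our functor is extension by zero along $M^I\subset M_U$, followed by a base change of the equivalence in Proposition \ref{prop:fm}. That base change is again an equivalence, since the kernel and its inverse are flat up to shift.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hom}]
By Lemma \ref{lem:partial}, the target is $H^j(M^0,\lim\cH_{U,D})^\bT$, where $\cH_{U,D}$ is the $!$-restriction of $h_{D*}F$ to the diagonal. Let $\cG_D\to M_U$ be the preimage of the diagonal under $h_D$. It is the group of automorphisms on $X\setminus0$ which are trivialized in $\widehat Y_D$. By base change, $\cH_{U,D}$ is the pushforward of the $!$-restriction of $F$ to $\cG_D$.

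By Lemma \ref{lem:units}, this restriction is supported along the unit of $\cG_D$. We filter by infinitesimal neighborhoods of the unit \cite[Ch. 9, Sec. 5]{GR}. This gives an exhaustive filtration of $\cH_{U,D}$, natural in $D$, with quotients
$$\Sym^k(\Lie\cG_D)\ot i^!F,\qquad k\ge0.$$
The map in the statement is induced by the step $k=0$.

Put $\fl=H^0(X\setminus0,\Lie J)$. The tangent complex of $\fg/G\to\bar\fg$ is $(\Lie J)[1]$, and $T_{\bar\fg/\fc}$ is supported on the discriminant. So there is an exact triangle
$$\fl\ot\cO\to\Lie\cG_D\to R\Gamma\big(X\setminus(\{0\}\cup D),T_{\bar\fg/\fc}\big)[-1].$$
The last term vanishes on $M_a$ when $D=D(a)$. By Lemma \ref{lem:fiber}, the map
$$\Sym^k\fl\ot i^!F\to\lim\big(\Sym^k(\Lie\cG_D)\ot i^!F\big)$$
is an isomorphism on every geometric fiber. Since $B$ is Noetherian, it is an isomorphism. Finite limits commute with the filtration. So $\lim\cH_{U,D}$ is filtered with quotients $\Sym^k\fl\ot i^!F$.

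Now $\Lie J=\bigoplus L^{1-d_r}$, where the $d_r\ge2$ are the degrees of $W$. Hence $\fl$ has loop weights at least $N$. Apply Lemma \ref{lem:filt} and Proposition \ref{prop:compare}(2). In degrees up to $j+1$, the terms with $k>0$ have no invariants. The term $k=0$ computes $H^j(\fY,i^!F)^\bT=\Hom^j(1,F)$. The same bound on weights gives the second claim.

For $G^\vee$, the restriction of $F$ to $\cG_D$ is supported along $Z$ instead of the unit. So the morphisms over all of $M$ form the free $\C[Z]$-module on $\Hom^j(1,F)$. The idempotents of $\C[Z]$ project onto the components $M^\gamma$, and the claim follows.
\end{proof}

\subsection{Wilson and 't Hooft lines}
Let ${}^tT'_\theta\in\cC_{G^\vee}$ be obtained from $T'_\theta$ by exchanging the two copies of $\fY$.

\begin{Proposition}\label{prop:relations}
For $N$ as in Proposition \ref{prop:thooft}, there are isomorphisms in $\cB_N$ over $M^0$:
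\begin{equation}\label{eq:rel}
T'_\mu*\cP_\bullet\cong\cP_\bullet*V'_\mu,\qquad V'_\theta*\cP_\bullet\cong\cP_\bullet*{}^tT'_\theta.
\end{equation}
\end{Proposition}
\begin{proof}
Both $T'_\mu*\cP_I$ and $\cP_I\ot V'_\mu$ are pushed forward from $M^0_U\times_UM^\vee_U$, so we work there. After tensoring with $\cP_D$, they are identified by Proposition \ref{prop:thooft}. By Nakayama's lemma, the first therefore lies in degrees $\le1$.

The second is a complex of MCM sheaves in degrees $\ge0$. So its local cohomology along the singular locus lies in degrees $\ge3$. Hence the mapping space between the two is unchanged by restriction to the smooth locus. There $\cP_D$ is invertible, and we have isomorphisms compatible for all $(U,D)$. They extend uniquely and compatibly. Each extension becomes an isomorphism after tensoring with $\cP_D$, so it is one.

The second relation follows by transposing the first on $M^0\times_BM^0$, where $\cP$ and $\vartheta_D$ are symmetric.
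\end{proof}

\subsection{Components}
The object $\cP_\bullet$ has one summand for each component of $M$. We identify these summands using a parabolic structure at infinity.

\begin{Proposition}\label{prop:bimodule}
For $N$ as in Proposition \ref{prop:thooft}, there are bimodules $\cB'_N$ with objects $\cP_\bullet$ satisfying \textup{(\ref{eq:rel})}. For fixed $F,F'\in\cC_G$ and $j \in \Z$, the map
$$\Hom^j(F,F')\to\Hom^j(F*\cP_\bullet,F'*\cP_\bullet)$$
is bijective for $N\gg0$. The same holds for $\cC_{G^\vee}$.
\end{Proposition}
\begin{proof}
Let $\pi:M^{par}\to M$ classify Borel reductions at $\infty$ which contain the Higgs field. Then $\pi_*\cO$ is $\cO$ tensored with the coinvariant algebra of $W$, whose generators have loop weight $N$. The group $\Omega$ is the normalizer of an Iwahori subgroup modulo that subgroup. So it acts on $M^{par}$ and permutes the components simply transitively. This action commutes with $\bT$, with $P$ \cite{Yun}, and with Hecke modifications at $0$. Define $\cB^{par}_N$ by replacing $M$ with $M^{par}$ in the definition of $\cB_N$. We lift the action of $\Omega$ to this bimodule.

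Outside codimension two, $M^{par}$ is the cameral cover of $M$ at $\infty$. There $\pi\circ\omega$ is the translate of $\pi$ by $u_{\mu_\omega}$, where $\mu_\omega$ is the translation part of $\omega\in\Omega$. So (\ref{eq:aj}) gives an isomorphism of reflexive sheaves
\begin{equation}\label{eq:omega}
\omega^*\pi^*\cP\cong(\pi^*\cP\ot\cW_{\mu_\omega})^{\vee\vee}.
\end{equation}

Let $Y_D^{par}$ be the parabolic version of $Y_D$. Let $Y_D^\infty$ be the quotient of $M^{\vee D}$ by the $J^\vee$-torsors trivialized at $\infty$. Both involve only $X\setminus I$, so they extend over $\widehat U$. The reflexive sheaves $\cW_\mu$ are defined on their fiber product. By (\ref{eq:omega}), we have there an identity of local classes
$$\omega^*\pi^*\vartheta_D=\pi^*\vartheta_D+[\cW_{\mu_\omega}].$$
It holds over $U$, and therefore over $\widehat U$ by Proposition \ref{prop:local}. Indeed, the map $\psi$ in that proof preserves centralizers and all Iwahori subalgebras.

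Reflexive tensor product with $\cW_{\mu_\omega}$ thus identifies $\pi^*\alpha_D$ with $\omega^*\pi^*\alpha_D$. These identifications satisfy the cocycle condition, because the characters $\mu_\omega$ of $J^\vee_\infty$ do. They are pulled back from $X\setminus0$, so they commute with both Hecke actions. They also commute with the transition functors, since $\infty\notin D\setminus D'$. This defines the action. By (\ref{eq:omega}) we have $\omega^*\pi^*\cP_\bullet\cong\pi^*\cP_\bullet$.

Put $\cB'_N=(\cB_N^{par})^\Omega$. Restriction to the component over $M^0$ is an equivalence of categories. Let the new $\cP_\bullet$ be the object corresponding to $\pi^*\cP_\bullet$ on this component. Its underlying object is isomorphic to $\pi^*\cP_\bullet$ on every component. So (\ref{eq:rel}) follows from Proposition \ref{prop:relations}. For the last claim we may take $F=1$, by rigidity. It then follows from Proposition \ref{prop:hom} and the description of $\pi_*\cO$.
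\end{proof}

\section{S-duality}\label{sec:duality}

We now prove Theorem \ref{thm:main}. We construct the equivalence (Proposition \ref{prop:equiv}), show that it is t-exact (Proposition \ref{prop:texact}), and compute its effect on labels (Proposition \ref{prop:labels}).

\subsection{The equivalence}
Call an object of $\cC_G$ \emph{$\lambda$-leading} if it is a sheaf on $\cR_{\le\lambda}$ which restricts to a line bundle on $\cR_\lambda$.

The stabilizer of $z^\lambda$ maps to $G\times G$ by evaluation in the two copies of $\fY$. Its image is $P_\lambda\times_{L_\lambda}P^-_\lambda$, for a pair of opposite parabolics. The quotient of $G\times G$ by this subgroup is quasi-affine, being an orbit in the Vinberg semigroup. We use two consequences. Every representation of the subgroup embeds in a restricted representation of $G \times G$. The restricted representations also generate its bounded derived category as a thick subcategory.

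\begin{Lemma}\label{lem:gen}
Let $\cC'\subset\cC_G$ be a thick monoidal subcategory closed under grading shifts. Suppose it contains the Wilson lines and a $\lambda$-leading object for each $\lambda$. Then $\cC'=\cC_G$. The same holds for $G^\vee$.
\end{Lemma}
\begin{proof}
Coherent complexes on the $\cR_{\le\lambda}$ generate $\cC_G$. By induction on $\lambda$ and localization, it suffices to generate those on $\cR_\lambda$. Since $\cR_\lambda$ is a vector bundle over an orbit, they are generated by the bundles attached to representations of $L_\lambda$. By quasi-affineness, these lie in the thick subcategory generated by the restrictions of the $V*T*V'$, where $T$ is $\lambda$-leading.
\end{proof}

\begin{Proposition}\label{prop:equiv}
There is a monoidal equivalence $S:\cC_G\to\cC_{G^\vee}$, linear over the grading shifts. If $V_\lambda\in\Rep G^\vee$ is irreducible, then $T_\lambda:=S^{-1}(V_\lambda)$ is $\lambda$-leading. If $V_\mu\in\Rep G$ is irreducible, then $S(V_\mu)$ is $(-w_0\mu)$-leading.
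\end{Proposition}
\begin{proof}
Choose a nonprincipal ultrafilter on the set of $N$ in Proposition \ref{prop:bimodule}. Let $\cB$ be the idempotent completion of the ultraproduct of the $\cB'_N$. It is linear over the ultrapower $\bK$ of $\C$.

The categories $\cC_G\ot\bK$ and $\cC_{G^\vee}\ot\bK$ are those defined over the field $\bK$. Indeed, the latter are generated by sheaves defined over $\mathbb Q$. The field $\bK$ is algebraically closed of characteristic zero and has the cardinality of the continuum, so $\bK\cong\C$. We may therefore work over $\bK$, and we drop it from the notation.

Morphism spaces are finite-dimensional in each degree. So by Proposition \ref{prop:bimodule}, the functors
$$\cC_G\xrightarrow{\ -*\cP_\bullet\ }\cB\xleftarrow{\ \cP_\bullet*-\ }\cC_{G^\vee}$$
are fully faithful. Let $\cC'_G$ and $\cC'_{G^\vee}$ be the preimages of the intersection of their images. These are thick monoidal subcategories. The intersection is free of rank one as a module over each. Its endomorphisms as a right module form $\cC'_{G^\vee}$, so the left action defines a monoidal equivalence $S:\cC'_G\to\cC'_{G^\vee}$. It satisfies
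\begin{equation}\label{eq:S}
F*\cP_\bullet\cong\cP_\bullet*S(F).
\end{equation}

By (\ref{eq:rel}), $\cC'_G$ contains $\fg$, and $\cC'_{G^\vee}$ contains $\fg$ and the minuscule representations. Taking summands of tensor products, we see that both contain all Wilson lines.

Now consider $T_\lambda$. It is the generic member of a family over a complex variety. It is represented in the ultraproduct by members $T^{(N)}$, almost all of which avoid any given proper closed subset. So it suffices to show that almost all $T^{(N)}$ are $\lambda$-leading.

Evaluate (\ref{eq:S}) at a pair $(U,D)$, tensor with $\cP_D$, push forward along $\pi$, and invert the Fourier--Mukai transform. We find that $|W|$ copies of the global kernel of $T^{(N)}$ are isomorphic to $|W|$ copies of $K_{V_\lambda}$ over $M^0_U$. Such $U$ cover $B$. The claim follows from Lemmas \ref{lem:units} and \ref{lem:support} and Proposition \ref{prop:compare}(1). The transposed argument applies to $S(V_\mu)$. By Lemma \ref{lem:gen}, $\cC'_G=\cC_G$ and $\cC'_{G^\vee}=\cC_{G^\vee}$.
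\end{proof}

\subsection{Koszul-perverse sheaves}
Cohomology now refers to the Koszul-perverse t-structures.

\begin{Proposition}\label{prop:texact}
The equivalence $S$ is t-exact.
\end{Proposition}
\begin{proof}
We first show that $T_\lambda\in\KP_G$. By taking summands of products, we may assume $\lambda$ is minuscule or equal to $\theta$. If $\lambda$ is minuscule, then $T_\lambda$ lies in a single degree. This degree is zero because some power of $T_\lambda$ has the unit as a summand.

The object $T_\theta$ is self-dual. Exactly one of its cohomology objects is not supported on $\cR_0$, so that one lies in degree zero. Suppose there are others. By self-duality, the lowest then lies in a degree $-k<0$. It contains a simple object $V$ which is a shifted Wilson line. Some power $V^{*n}$ contains a shift $1'\in\KP_G$ of the unit. By exactness of convolution we obtain a nonzero map $1'[nk]\to T_\theta^{*n}$. Applying $S$ gives a nonzero map of negative degree between objects of $\KP_{G^\vee}$, which is impossible.

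The same argument shows that $S(V_\mu)\in\KP_{G^\vee}$. Let $\cE\subset\KP_G$ consist of the sums of those shifts of objects $V*T_\lambda*V'$ which lie in the heart. Then $S(\cE)\subset\KP_{G^\vee}$.

Next we show that every simple $Q\in\KP_G$ embeds in an object of $\cE$. Let $\lambda$ be its magnetic charge, and let $j$ be the inclusion of the complement of $\cR_{\le\lambda}\setminus\cR_\lambda$. By quasi-affineness, there is a nonzero map $j^*Q\to j^*E$, where $E\in\cE$ is a shift of some $V*T_\lambda*V'$.

The boundary of $\Gr_\lambda$ is the zero set of a section $s$ of the bundle attached to a representation $R$ of $G\times G$. For $s$ one takes the leading coefficient of the action on an irreducible representation with regular highest weight. The Koszul complexes of the sections $s^n$ of $R_n=\Sym^nR$ give
$$j_*j^*E\cong\mathop{\mathrm{colim}}_n\,[R_n\to\wedge^2R_n\to\cdots]\ot E,$$
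with $R_n$ in degree zero. All the terms $\wedge^kR_n\ot E$ lie in $\cE$, and $\Hom(Q,j_*j^*E)\ne0$. It follows that $\Hom(Q,R_n\ot E)\neq0$ for some $n$, as claimed.

Now let $F\in\KP_{G^\vee}$. Suppose the top cohomology of $S^{-1}(F)$ lies in a degree $k>0$. Embedding a simple quotient of it in some $E\in\cE$ gives a nonzero map $S^{-1}(F)\to E[-k]$. This is impossible since $S(E)\in\KP_{G^\vee}$. So $S^{-1}$ is right t-exact. By symmetry so is $S$, and hence both are t-exact.
\end{proof}

\begin{Proposition}\label{prop:labels}
If $Q$ is simple with label $(\lambda,\mu)$, then $S(Q)$ has label $(-\mu,\lambda)$.
\end{Proposition}
\begin{proof}
Restrict to the locus where $\Delta$ is nonzero at $0$, and choose a cameral point. The reduced stack $\cR/G_\cO$ then becomes a disjoint union, indexed by $\Lambda$, of classifying stacks of $T_\cO$. So each $F\in\cC_G$ has a virtual generic multiplicity at every pair $(\lambda,\mu)$, and similarly for $G^\vee$.

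On a general Hitchin fiber, $(\lambda,\mu)$ contributes $\cP\ot(\cW_\mu\boxtimes\cW_\lambda)$ to $F*\cP$. A pair $(\lambda',\mu')$ contributes $\cP\ot(\cW_{-\lambda'}\boxtimes\cW_{\mu'})$ to $\cP*S(F)$. By Lemma \ref{lem:units}, distinct bounded pairs give nonisomorphic line bundles for $N\gg0$. These line bundles are therefore orthogonal. So by (\ref{eq:S}), the multiplicity of $(\lambda,\mu)$ in $F$ equals that of $(-\mu,\lambda)$ in $S(F)$. In particular, $T_\lambda$ has electric charge zero on $\cR_\lambda$.

Let $(\lambda',\mu')$ be the label of $S(Q)$, and let $V_\mu$ have extremal weight $\mu$. Up to shift, $Q$ is a composition factor of $V_\mu*T_\lambda$. So $S(Q)$ is a composition factor of $S(V_\mu)*V_\lambda$, which gives $|\lambda'|\le|\mu|$. But $(-\mu,\lambda)$ occurs in $S(Q)$, which is supported on $\cR_{\le\lambda'}$. Hence $\lambda'$ is conjugate to $-\mu$, and we may take $\lambda'=-\mu$.

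Then $\lambda$ is a weight of the irreducible representation of $L_{\lambda'}$ with extremal weight $\mu'$. On the other hand $(\mu',\mu)$ occurs in $Q$, so $|\mu'|\le|\lambda|$. Thus $\lambda$ is itself extremal. This proves the proposition, and with it Theorem \ref{thm:main}.
\end{proof}

\begin{thebibliography}{CWtm}

\bibitem[Ari]{Ari} D. Arinkin, \emph{Autoduality of compactified Jacobians for curves with plane singularities}, J. Algebraic Geom. 22 (2013).

\bibitem[AF]{AF} D. Arinkin and R. Fedorov, \emph{Partial Fourier--Mukai transform for integrable systems with applications to Hitchin fibration}, Duke Math. J. 165 (2016).

\bibitem[BD]{BD} A. Beilinson and V. Drinfeld, \emph{Quantization of Hitchin's integrable system and Hecke eigensheaves}, preprint.

\bibitem[BB]{BB} R. Bezrukavnikov and A. Braverman, \emph{Geometric Langlands correspondence for $D$-modules in prime characteristic: the $GL(n)$ case}, Pure Appl. Math. Q. 3 (2007).

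\bibitem[BFM]{BFM} R. Bezrukavnikov, M. Finkelberg, and I. Mirkovi\'c, \emph{Equivariant homology and $K$-theory of affine Grassmannians and Toda lattices}, Compos. Math. 141 (2005).

\bibitem[BFN]{BFN} A. Braverman, M. Finkelberg, and H. Nakajima, \emph{Towards a mathematical definition of Coulomb branches of 3-dimensional $\mathcal N=4$ gauge theories, II}, Adv. Theor. Math. Phys. 22 (2018).

\bibitem[CW2]{CW2} S. Cautis and H. Williams, \emph{Canonical bases for Coulomb branches of 4d $\mathcal N=2$ gauge theories}, arXiv:2306.03023.

\bibitem[CWig]{CWig} S. Cautis and H. Williams, \emph{Ind-geometric stacks}, arXiv, 2023.

\bibitem[CWtm]{CWtm} S. Cautis and H. Williams, \emph{Tamely presented morphisms and coherent pullback}, arXiv, 2023.

\bibitem[CZ]{CZ} T.-H. Chen and X. Zhu, \emph{Geometric Langlands in prime characteristic}, Compos. Math. 153 (2017).

\bibitem[DFP]{DFP} G. Dhillon, R. Fedorov, and T. Pantev, \emph{On the local Langlands duality for Hitchin systems}, arXiv:2612.34445.

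\bibitem[DP]{DP} R. Donagi and T. Pantev, \emph{Langlands duality for Hitchin systems}, Invent. Math. 189 (2012).

\bibitem[Fal]{Fal} G. Faltings, \emph{Stable $G$-bundles and projective connections}, J. Algebraic Geom. 2 (1993).

\bibitem[FC]{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[GR]{GR} D. Gaitsgory and N. Rozenblyum, \emph{A study in derived algebraic geometry, Vol. II}, Amer. Math. Soc., 2017.

\bibitem[GKM]{GKM} M. Goresky, R. Kottwitz, and R. MacPherson, \emph{Codimensions of root valuation strata}, Pure Appl. Math. Q. 5 (2009).

\bibitem[SGA2]{SGA2} A. Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

\bibitem[HO]{HO} R. Hartshorne and A. Ogus, \emph{On the factoriality of local rings of small embedding codimension}, Comm. Algebra 1 (1974).

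\bibitem[Kal]{Kal} D. Kaledin, \emph{Derived equivalences by quantization}, Geom. Funct. Anal. 17 (2008).

\bibitem[Kas]{Kas} M. Kashiwara, \emph{Kazhdan--Lusztig conjecture for a symmetrizable Kac--Moody Lie algebra}, The Grothendieck Festschrift II, Birkh\"auser, 1990.

\bibitem[Kol]{Kol} J. Koll\'ar, \emph{Higher direct images of dualizing sheaves I, II}, Ann. of Math. 123, 124 (1986).

\bibitem[Lia]{Lia} S. Liang, \emph{A coherent version of geometric Satake equivalence for type A}, arXiv:2601.07390.

\bibitem[Ng\^o]{Ngo} B. C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES 111 (2010).

\bibitem[Ray]{Ray} M. Raynaud, \emph{Faisceaux amples sur les sch\'emas en groupes et les espaces homog\`enes}, Lecture Notes in Math. 119, Springer, 1970.

\bibitem[Tod]{Tod} Y. Toda, \emph{The Dolbeault geometric Langlands correspondence for type A groups beyond the elliptic locus}, arXiv:2606.28878.

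\bibitem[Tra]{Tra} R. Travkin, \emph{Quantum geometric Langlands correspondence in positive characteristic: the $GL_N$ case}, Duke Math. J. 165 (2016).

\bibitem[Yun]{Yun} Z. Yun, \emph{Global Springer theory}, Adv. Math. 228 (2011).

\end{thebibliography}

\end{document}
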